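\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\HDZ}{\mathsf{HDZ}}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\res}{{\restriction}}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\nor}{nor}
\DeclareMathOperator{\Bad}{Bad}
\renewcommand{\subset}{\subseteq}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{An almost-everywhere projection theorem for arbitrary sets is independent of ZFC}
\author{Claude}
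\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that it is consistent with ZFC that every set $E\subset\R^d$, measurable or not, satisfies $\dimH\pi_V[E]\ge\frac kd\dimH E$ for almost every $k$-plane $V$.
The exceptional planes form a set of codimension at least one.
In particular, every planar set keeps half of its dimension outside a set of directions of dimension zero.
The statement fails if $\cov(\mathcal M)=\non(\HDZ)$, so it is independent of ZFC.
\end{abstract}

\section{Introduction}

Many theorems of fractal geometry are proved for analytic sets, by putting a measure on the set.
The cardinal invariants of Hausdorff null ideals concern sets that need not carry any such measure~\cite{SS,ES}.
Some geometry survives there.
Using the Furstenberg set estimate of Ren and Wang~\cite{RW}, Goto~\cite{Goto} showed that the uniformity and the covering number of the $s$-dimensional null ideal do not depend on $s\in(0,1)$; see also Y.~Wang's zero--one law for Turing ideals~\cite{Wang}.

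That estimate holds for arbitrary sets, but the closely related projection theorems need not.
Let $G(d,k)$ be the space of $k$-dimensional linear subspaces of $\R^d$, a manifold of dimension $k(d-k)$.
Let $\pi_V$ be the orthogonal projection onto $V$, and let $\dimH$ denote Hausdorff dimension.
We list the closest earlier results.
\begin{enumerate}
\item If $E$ is analytic, then $\dimH\pi_V[E]=\min\{\dimH E,k\}$ for almost every $V$ (Marstrand~\cite{Marstrand}, Mattila~\cite{Mattila}).
\item If $E$ is analytic, then the planes with $\dimH\pi_V[E]<\frac kd\dimH E$ form a set of codimension at least one. Stronger forms are due to Bourgain~\cite{Bourgain} and He~\cite{He}.
\item Under CH, some planar set of dimension $1$ has all its projections of dimension $0$ (Davies~\cite{Davies}).
\item The formula in (1) holds for every set whose Hausdorff and packing dimensions agree (Lutz--Stull~\cite{LS}; see also Orponen~\cite{Orponen}).
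\end{enumerate}

By (3), ZFC does not prove that a set of positive dimension has even one projection of positive dimension.
Slaman~\cite[Problem~7.1]{Problems} asked whether Davies's example can be constructed in ZFC.
We show that, on the contrary, all of (2) can hold without any assumption on the set.

\begin{thm}\label{thm:main}
If ZFC is consistent, then so is ZFC together with the following statement.
For all $0<k<d$ and every $E\subset\R^d$,
\begin{equation}\label{eq:main}
\dimH\Bigl\{V\in G(d,k):\dimH\pi_V[E]<\frac kd\dimH E\Bigr\}\le k(d-k)-1 .
\end{equation}
\end{thm}

In the plane the exceptional set has dimension zero.
For so small an exceptional set the factor $\frac12$ cannot be raised, even for Borel sets, because of grid examples going back to Kaufman and Mattila~\cite{KM}.
We do not obtain the full formula in (1), and we do not know whether it can hold for all sets.

Let $\HDZ$ be the ideal of sets of reals of Hausdorff dimension zero and $\mathcal M$ the meager ideal.
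Thus $\non(\HDZ)$ is the least size of a set of positive dimension, and $\cov(\mathcal M)$ is the least number of meager sets covering $\R$.
In Section~\ref{sec:fail} we observe that \eqref{eq:main} implies $\cov(\mathcal M)<\non(\HDZ)$, which completes the proof of independence.

The main difficulty is that each exceptional plane $V$ has its own cover of $\pi_V[E]$.
At scale $2^{-n}$ there are doubly exponentially many possible covers, too many for our generic objects to capture at every scale.
We split each cover into a part with a short description, which can be captured, and a remainder that contains any given point only rarely.
The tool for this is a sampling lemma for countable support iterations, proved in Section~\ref{sec:sampling}.

Our forcing is a variant of the tree forcings with norms in~\cite[Chapter~7]{BJ}, and norms measuring which sets can be captured appear in~\cite{ES}.
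Representing iteration conditions by subsets of a product is a familiar idea~\cite{CP,Zapletal}.
From finite combinatorics we borrow the minimax theorem, multiplicative weights~\cite{AHK}, and conditioning on a kernel as in work on sunflowers~\cite{ALWZ}.

Natural numbers are identified with their sets of predecessors, and $\log$ means $\log_2$.

\section{\texorpdfstring{$(*)$ implies $\dimH\pi_V[E]\ge\frac kd\dimH E$}{(*) implies the projection estimate}}

A \emph{system} consists of the following objects:
\begin{enumerate}
\item an infinite set $\Omega$ of positive integers such that the sets $\Omega_i=\Omega\cap[8^i,8^{i+1})$ have bounded size;
\item for $n\in\Omega$, nonempty sets $\Sigma_n,\Xi_n,\Lambda_n$ of size $2^{O(n)}$ and a map $F_n:\Sigma_n\times\Xi_n\to\Lambda_n$;
\item an integer $r\ge1$ and sets $\Bad_n(T)\subset\Sigma_n$ for $T\in\Sigma_n^{<r}$;
\item reals $b>0$ and $0<c'<c$.
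\end{enumerate}
Call $(\theta_1,\dots,\theta_r)\in\Sigma_n^r$ \emph{independent} if $\theta_j\notin\Bad_n(\theta_1,\dots,\theta_{j-1})$ for all $j$.
We require that for all large $n$, all independent tuples, and all $P_1,\dots,P_r\subset\Lambda_n$ of size at most $2^{cn}$,
\begin{equation}\label{eq:system}
\bigl|\{x\in\Xi_n:F_n(\theta_j,x)\in P_j\text{ for all }j\le r\}\bigr|\le2^{bn}.
\end{equation}

For $Y\subset\prod_n\Xi_n$, let $\dim Y$ be the infimum of those $s$ for which there are sets $A_n$ with $|A_n|\le2^{sn}$ such that each $x\in Y$ has $x_n\in A_n$ infinitely often.
We use the same definition in $\prod_n\Lambda_n$.
For $\theta\in\prod_n\Sigma_n$, put $F_\theta(x)=\langle F_n(\theta_n,x_n):n\in\Omega\rangle$.
We shall force the following principle.

\begin{itemize}
\item[$(*)$] For every system and every $Y$ with $\dim Y>b$, there are $\cT_n\subset\Sigma_n^{<r}$ with $|\cT_n|\le2^{o(n)}$ such that every $\theta$ with $\dim F_\theta[Y]<c'$ satisfies $\theta_n\in\bigcup_{T\in\cT_n}\Bad_n(T)$ for infinitely many $n$.
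\end{itemize}

\begin{thm}\label{thm:geometry}
The principle $(*)$ implies \eqref{eq:main} for every $E\subset\R^d$.
\end{thm}
\begin{proof}
Fix $0<t<\frac kd\dimH E$.
By countable stability, it suffices to bound the dimension of the set of $V$ with $\dimH\pi_V[E]<t$, and we may assume that $E\subset[0,1)^d$.
Give $G(d,k)$ the metric $\|\pi_V-\pi_{V'}\|$.

For a small $\varepsilon>0$, put $\Omega=\{\lfloor(1+\varepsilon)^j\rfloor:j\in\omega\}$, $c'=(1+2\varepsilon)t$, $c=(1+3\varepsilon)t$, $r=d$ and $\tau_n=2^{-\varepsilon n}$.
Let $\Sigma_n$ be a maximal $2^{-n}$-separated subset of $G(d,k)$, and let $\Xi_n=2^{-n}\mathbb Z^d\cap[0,1)^d$.
Let $F_n(V,x)$ be a point of $2^{-n}\mathbb Z^d$ nearest to $\pi_Vx$, and let $\Lambda_n$ be the range of $F_n$.

For a subspace $U$, put
\[
\Gamma(U)=\{V\in G(d,k):\dim(U+V)<\min\{d,\dim U+k\}\}.
\]
This is a rotation of one of finitely many proper algebraic subsets of $G(d,k)$.
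Hence it is covered by $O(\tau^{1-k(d-k)})$ balls of radius $\tau$, uniformly in $U$.
Given $V_1,V_2,\dots$, put $U_0=\{0\}$ and
\[
U_j=\begin{cases}U_{j-1}+V_j&\text{if }\dim U_{j-1}+k<d,\\ U_{j-1}\cap V_j&\text{otherwise.}\end{cases}
\]
Let $\Bad_n(V_1,\dots,V_{j-1})$ consist of the planes in $\Sigma_n$ within distance $\tau_n$ of $\Gamma(U_{j-1})$.

We check \eqref{eq:system}, which here is an inequality of Loomis--Whitney type.
Let $X$ be uniformly distributed on the set $A$ to be counted, assumed nonempty.
Let $h(U)$ be the Shannon entropy of the dyadic cube of side $2^{-n}$ containing $\pi_UX$.
If $V$ has distance more than $\tau_n$ from $\Gamma(U)$, then every nonzero principal angle between $U$ and $V$ exceeds $\tau_n$, since closing that angle would move $V$ into $\Gamma(U)$.
So $|\pi_{U+V}x|\le O(1/\tau_n)(|\pi_Ux|+|\pi_Vx|)$.
Also, $\pi_{U\cap V}x$ is a $1$-Lipschitz function of each of $\pi_Ux$ and $\pi_Vx$.
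For large $n$, submodularity of entropy therefore gives
\[
h(U+V)+h(U\cap V)\le h(U)+h(V)+O(\varepsilon n).
\]
For an independent tuple, $\dim U_j$ is the remainder of $jk$ modulo $d$.
So the second case of the recursion occurs for exactly $k$ values of $j\le d$, and in that case $U_{j-1}+V_j=\R^d$.
Summing over $j$, we get
\[
k\log|A|\le\sum_{j\le d}h(V_j)+O(\varepsilon n)\le dcn+O(\varepsilon n),
\]
with constants depending only on $d$.
If $\varepsilon$ is small, \eqref{eq:system} thus holds with some $b<\dimH E$.

Replace each point of $E$ by a sequence of nearest points in the sets $\Xi_n$.
The resulting set $Y$ has $\dim Y\ge\dimH E>b$.
Suppose that $\dimH\pi_V[E]<t$, and let $\theta_n\in\Sigma_n$ be nearest to $V$.
There is a family of dyadic cubes, at most $2^{tj}$ of side $2^{-j}$ for each $j$, that covers every point of $\pi_V[E]$ infinitely often.
Rounding $j$ down into $\Omega$ shows that $\dim F_\theta[Y]\le(1+\varepsilon)t<c'$.
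By $(*)$, for infinitely many $n$ the plane $V$ lies in one of $2^{o(n)}\tau_n^{1-k(d-k)}$ balls of radius $3\tau_n$.
These balls do not depend on $V$, and \eqref{eq:main} follows.
\end{proof}

\section{The forcing}

From now on $k$ is a running index, and $\bV$ is the ground model.
Put
\[
e(h)=2^{2^h},\qquad a_0=0,\qquad a_{k+1}=2^{a_k^2},\qquad I_k=[a_k,a_{k+1}).
\]
Note that $e(h+1)=e(h)^2$.
For $i\in I_k$, let $B_i=2^{e(4a_{k+1})}$, and let $\bS_i$ be the family of subsets of $B_i$ of size at most $e(2i)$.
Put $\bS=\prod_i\bS_i$.

We define families of \emph{demands}.
Put $\cD_0(i)=\{\emptyset\}$, and for $1\le m\le i\in I_k$ put
\[
\cD_m(i)=\begin{cases}
\{F\subset e(mi):|F|\le e(a_k+m)\}&\text{if }i<a_{k+1}/m,\\
\{F\subset B_i:|F|\le e(i+m)\}&\text{if }i\ge a_{k+1}/m.
\end{cases}
\]
These families are contained in $\bS_i$.
For $m<i$, the union of two members of $\cD_m(i)$ belongs to $\cD_{m+1}(i)$.

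The \emph{norm} of a nonempty $A\subset\bS_i$ is the largest $m\le i$ such that each demand in $\cD_m(i)$ is contained in a member of $A$.
If $A_0\cup A_1$ has norm at least $m+1$, then $A_0$ or $A_1$ has norm at least $m$: otherwise take the union of two demands witnessing the failures.

Let $\bQ$ consist of the nonempty trees $T\subset\bigcup_n\prod_{i<n}\bS_i$ without terminal nodes such that $\nor_T(\sigma)\to\infty$ as $|\sigma|\to\infty$.
Here $\nor_T(\sigma)$ is the norm of $\{S:\sigma^\frown S\in T\}$.
The order is inclusion.
We write $T[\sigma]$ for the nodes comparable with $\sigma$, and $T\res L$ for the nodes of length at most $L$.

\begin{lem}\label{lem:pure}
Let $T\in\bQ$, let $L,n\in\omega$, and let $\mathcal O\subset\bQ$ be open and dense.
There is $T'\le T$ with $T'\res L=T\res L$ such that
\begin{equation}\label{eq:pure}
\nor_{T'}(\sigma)\ge\min\{\nor_T(\sigma),n\}-1
\end{equation}
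for all $\sigma\in T'$, and $T'[\sigma]\in\mathcal O$ for all sufficiently long $\sigma\in T'$.
\end{lem}
\begin{proof}
Call $\nu\in T$ good if some $T'\le T[\nu]$ satisfies \eqref{eq:pure} at all nodes extending $\nu$ and has the last property in the statement.
If the good successors of $\nu$ form a nonempty set of norm at least $\nor_T(\nu)-1$, then $\nu$ is good.
So the bad successors of a bad node form such a set.
Above a bad node we thus obtain a condition all of whose later nodes are bad.
Extend it into $\mathcal O$.
Every sufficiently long node of the extension is good, a contradiction.
Hence all nodes are good, and we take the union of witnesses for the nodes of length $L$.
\end{proof}

A fusion with Lemma~\ref{lem:pure} shows that $\bQ$ is proper.
Assume CH, and let $\bP=\bP_{\omega_2}$ be the countable support iteration of $\bQ$.
Write $\dot s=\langle\dot s_\alpha:\alpha<\omega_2\rangle$ for the generic elements of $\bS$.
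We use the standard facts on such iterations~\cite{Baumgartner,BJ}: $\bP$ is proper and $\aleph_2$-c.c., each real appears at a stage $\alpha<\omega_2$, each such stage satisfies CH, and the quotient is equivalent to the iteration of $\bQ$ along $[\alpha,\omega_2)$ computed there.

A condition \emph{reads} a name from a finite set $J\subset\omega_2$ if it forces that name to equal a ground model function of finitely many values $\dot s_\beta(i)$ with $\beta\in J$.

\begin{lem}\label{lem:read}
Let $p\in\bP_\delta$, let $J\subset\delta$ be finite, let $L,n\in\omega$, and let $\tau$ name an element of $\bV$.
There are $L'>L$ and $q\le p$ reading $\tau$ from $J$ such that, for each $\beta\in J$:
\begin{enumerate}
\item $q\res\beta$ forces that $q(\beta)\res L=p(\beta)\res L$, that \eqref{eq:pure} holds for $q(\beta)$ and $p(\beta)$, and that all nodes of $q(\beta)$ of length at least $L'$ have norm at least $n+1$;
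\item $q\res\beta$ reads $q(\beta)\res L$ from $J\cap\beta$.
\end{enumerate}
\end{lem}
\begin{proof}
We use induction on $|J|$.
If $J$ is empty, decide $\tau$.
Otherwise let $\beta=\max J$.
Choose a $\bP_{\beta+1}$-name $\dot p'$ for a ground model condition below $p$ that decides $\tau$ and whose restriction to $\beta+1$ is in the generic filter.
After forcing with $\bP_\beta$, Lemma~\ref{lem:pure} gives a tree $T'\le p(\beta)$, a level $\ell$ beyond which its norms are at least $n+1$, and a finite function $f$ such that $T'$ forces $\dot p'=f(\dot s_\beta\res\ell)$.
Apply the induction hypothesis to $p\res\beta$, $J\cap\beta$ and the name for $(\ell,f,p(\beta)\res L)$.
This gives $q\res\beta$, and we put $q(\beta)=T'$.
Now $\ell$ and $\dot p'$ have only finitely many possible values.
Enlarge $L'$ beyond those of $\ell$, and let $q$ agree with the value of $\dot p'$ above $\beta$.
\end{proof}

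Let $D$ be a countable set of ordinals.
A \emph{schedule} is a function $t:D\times\omega\to\omega$ with $t(\alpha,i)\le i$.
It is \emph{admissible} if $\lim_it(\alpha,i)=\infty$ for each $\alpha$.

Given a clopen $C\subset\bS^D$, list in lexicographic order a finite set of pairs $(\alpha,i)$ that determine membership in $C$.
At step $(\alpha,i)$, player I chooses $F\in\cD_{t(\alpha,i)}(i)$, and player II chooses $y_\alpha(i)\in\bS_i$ containing $F$.
We call $C$ \emph{$t$-big} if II can ensure $y\in C$, and \emph{$t$-enforceable} if I can ensure $y\in C$.
Adding steps changes neither notion.
A clopen set is $t$-enforceable exactly when its complement is not $t$-big.
A closed set is $t$-big if all its clopen supersets are.
These notions are absolute, and closed sets are always reinterpreted in extensions.

For clopen $C$, let $C^\alpha$ be the clopen set of those $y\in\bS^{D\cap\alpha}$ for which the section $C_y\subset\bS^{D\setminus\alpha}$ is $t$-big.

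\begin{lem}\label{lem:big}
If $D\subset\omega_2$, $t$ is admissible, and $K\subset\bS^D$ is closed and $t$-big, then some condition forces $\dot s\res D\in K$.
\end{lem}
\begin{proof}
Write $K$ as a decreasing intersection of clopen sets $C_n$.
We construct $q$ with support $D$ so that $q\res\alpha$ forces $\dot s\res(D\cap\alpha)\in\bigcap_nC_n^\alpha$.
Limit stages are automatic, since each $C_n$ depends on finitely many coordinates.
At $\alpha\in D$, the sections of the sets $C_n^{\alpha+1}$ over the generic sequence form a decreasing sequence of $t$-big clopen subsets of $\bS$.
Each contains all branches of a tree whose nodes of length $i$ have norm at least $t(\alpha,i)$, namely the tree of winning positions for II.
Let $q(\alpha)$ be a limit point of these trees.
\end{proof}

A \emph{rate} is a nondecreasing function $m:\omega\to\omega$ with $m(k)\le k$.
Given an enumeration $D=\{\alpha_j:j\in\omega\}$, we identify $m$ with the schedule whose value at $(\alpha_j,i)$, for $i\in I_k$, is $m(k)$ if $j<m(k)$ and $0$ otherwise.
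Unbounded rates are admissible, and every admissible schedule dominates an unbounded rate.

\begin{lem}\label{lem:copies}
Let $O_i$ be finite sets, and let $R_i\subset O_i\times\bS$ be clopen.
For each $\beta<\omega_2$, let $\dot z_\beta$ name an element of $\prod_iO_i$, and let $p_\beta$ force $(\dot z_\beta(i),\dot s_\beta)\in R_i$ for all large $i$.
Then in some extension by an initial segment of $\bP$ there are a set $D=\{\alpha_j:j\in\omega\}$ with $\alpha_0=\min D$, an unbounded rate $u$, a $u$-big closed set $K\subset\bS^D$, continuous maps $\varphi_i:\bS^D\to O_i$, and $i_*\in\omega$ such that:
\begin{enumerate}
\item $(\varphi_i(y),y_{\alpha_0})\in R_i$ for all $y\in K$ and $i\ge i_*$;
\item for unboundedly many $\beta<\omega_2$ there is a set $D_\beta$ with least element $\beta$, order isomorphic to $D$ and identified with it, such that the rest of the iteration forces
\[
\dot s\res D_\beta\in K\ \Longrightarrow\ p_\beta\in\dot G\text{ and }\dot z_\beta=\langle\varphi_i(\dot s\res D_\beta):i\in\omega\rangle.
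\]
\end{enumerate}
\end{lem}
\begin{proof}
Fix $\beta$.
Let $q_0\le p_\beta$ decide a bound $i_*$ for the exceptional $i$, and put $L_0=0$.
Obtain $q_{n+1}$ and $L_{n+1}$ by applying Lemma~\ref{lem:read} to $q_n,J_n,L_n,n$ and $\dot z_\beta(n)$.
Here the finite sets $J_n$ increase, and their union $\Delta$ contains all the supports and $[\beta,\beta+\omega)$.
Let $q$ be the coordinatewise intersection.
For $\gamma\in J_n$, the nodes of $q(\gamma)$ with length in $[L_{n+1},L_{n+2})$ are forced to have norm at least $n$.
So $q$ is a condition, and its norms are bounded below by an admissible schedule $t\in\bV$ on $\Delta$.
It reads $\dot z_\beta(i)$ by a continuous map $\varphi_i$ into $O_i$.

Let $K_\beta$ be the intersection of all clopen $C$ such that $q$ forces $\dot s\res\Delta\in C$.
A generic filter with $s\res\Delta\in K_\beta$ contains $q$.
Indeed, if it contains $q\res\gamma$, then the finite levels of $q(\gamma)$ are given by the functions reading them.
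That $s_\gamma$ passes through one such level is a clopen statement forced by $q$.
So $s_\gamma$ is a branch of $q(\gamma)$, and the filter contains $q\res(\gamma+1)$.

Moreover, $q\res\alpha$ forces $\dot s\res(\Delta\cap\alpha)\in C^\alpha$ for every such $C$ and every $\alpha$.
This follows from the norm bounds, by downward induction over the finitely many coordinates on which $C$ depends.
Hence $q\res\beta$ forces that the section of $K_\beta$ over $\dot s\res(\Delta\cap\beta)$ is $t$-big.

Now let $\beta$ range over the ordinals of cofinality $\omega_1$.
By Fodor's lemma and CH, there is a stationary set on which $\Delta\cap\beta$ is constant and $\Delta,t,K_\beta,\langle\varphi_i\rangle,i_*$ agree up to order isomorphism.
Take one $\beta$ from this set and force with $\bP_\beta$ below its $q\res\beta$.
Let $K$ be the common section, and restrict the maps $\varphi_i$ accordingly.
The sets $\Delta\setminus\beta$ for the later $\beta$ in the stationary set are the required copies.
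\end{proof}

\section{Sampling}\label{sec:sampling}

Fix $D=\{\alpha_j:j\in\omega\}$, an unbounded rate $u$, and an integer $r\ge1$.
Let $k_*$ be sufficiently large in terms of $r$, with $u(k_*)\ge2$.
For $k\ge k_*$ and $m\ge1$, put
\[
g_k=\lceil a_{k+1}/u(k)\rceil,\qquad c_m=(10m)^{m+1}.
\]
Thus $2^{6a_k}\le a_{k+1}/k\le g_k<a_{k+1}$.
For a rate $m$, write $m\prec u$ if $m(k)=0$ for $k<k_*$ and $m(k)<u(k)$ for $k\ge k_*$.

Player II cannot obey arbitrarily many opponents at once.
The next lemma lets II obey a representative sample of them.

\begin{lem}\label{lem:sampling}
Let $C$ be a $u$-big clopen set, and let $\rho$ be a probability measure on a finite set $Z$.
For $z\in Z$, let $m_z\prec u$ and let $W_z$ be an $m_z$-enforceable clopen set.
For $k\ge k_*$ and $g_k\le h<a_{k+1}$, let $\cA_h$ be a family of at most $2^{e(h)}$ subsets of $Z^r$.

Then there are $y\in C$ and a probability measure $\rho_*$ concentrated on $\{z:y\in W_z\}$ with the following property.
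Suppose that $A\in\cA_h$, $h\in I_k$, $1\le m\le k$, $c_mh\le a_{k+1}$, and $m_z(k)\le m$ for every $z$ occurring in a member of $A$.
Then
\[
\rho_*^r(A)\le e(c_mh)\,\rho^r(A)+1/e(h).
\]
\end{lem}
\begin{proof}
We go through the finitely many relevant steps, constructing $y$ and changing $\rho$.
We keep the position winning for II in the game for $C$, and winning for I in the game for $W_z$ whenever $\rho(z)>0$.

Consider a step $(\alpha,i)$ with $i\in I_k$.
Let $Z_l$ consist of the $z$ in the current support whose schedule has value $l$ at this step, and let $F_z\in\cD_l(i)$ be a winning demand for $z$.
If the support equals $Z_0$, let II make a winning move and leave $\rho$ unchanged.
Otherwise $k\ge k_*$, and the schedule $u$ has value $u(k)$ at this step.
Put $Q=e(a_k)$ if $i<g_k$, and $Q=e(i)$ if $i\ge g_k$.

Partition each nonempty $Z_l$ with $l\ge1$ into classes according to $F_z$.
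Choose one class at random, with probability proportional to its mass, and move the whole mass of $Z_l$ proportionally onto it.
Leave $Z_0$ unchanged.
This defines a random probability measure with mean $\rho$.
Let $\rho'$ be the average of $Q$ independent copies.
With positive probability, both of the following hold:
\begin{enumerate}
\item[(a)] $\rho'\le|\cD_l(i)|\,Q^2\rho$ on $Z_l$, for every $l$;
\item[(b)] $(\rho')^r(A)\le\rho^r(A)+Q^{-1/4}$ whenever $A\in\cA_h$ and $e(h)\le Q^{1/4}$.
\end{enumerate}
Indeed, (a) fails only if a class of relative mass less than $1/(|\cD_l(i)|Q^2)$ is chosen, which has probability at most $k/Q$.
For (b), expanding the product shows that $(\rho')^r(A)$ has mean at most $\rho^r(A)+r^2/Q$.
Changing one copy changes it by at most $r/Q$.
By the bounded differences inequality~\cite{McDiarmid}, it exceeds its mean by $\frac12Q^{-1/4}$ with probability at most $\exp(-\sqrt Q/(2r^2))$.
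There are at most $2^{Q^{1/4}+1}$ sets to consider, so a union bound applies.

Fix such a $\rho'$.
Its support makes at most $kQ\le Q^2$ different demands, all in $\cD_{u(k)-1}(i)$.
By the choice of $Q$, their union belongs to $\cD_{u(k)}(i)$.
Let $y_\alpha(i)$ be a winning answer of II to this union, and replace $\rho$ by $\rho'$.
At the end we obtain $y$ and $\rho_*$.

Now fix $A,h,k,m$ as in the statement.
List $\alpha_0,\dots,\alpha_{m-1}$ in \emph{decreasing} order as $\gamma_1>\dots>\gamma_m$, and put $h_s=(10m)^sh$.
Steps with $i<a_{k+1}$ on other coordinates do not change $\rho^r(A)$, since the points occurring in $A$ are then in $Z_0$ or outside the support.
Call a step $(\gamma_s,i)$ \emph{early} if $i<h_s$.

At early steps we use (a), with $l\le m$.
If $i\in I_k$, then $i<a_{k+1}/m$, so
\[
\log|\cD_l(i)|\le e(a_k+m)(2^{mi}+1)\le2^{h+mh_s}.
\]
If $i<a_k$, then $\log|\cD_l(i)|\le\log|\bS_i|\le e(5a_k)\le2^h$.
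In both cases $\log Q^2\le2^{h_s}$.
There are at most $mh_s$ early steps on $\gamma_1,\dots,\gamma_s$.
Together they multiply $\rho^r(A)$ by a factor whose logarithm is at most $2rmh_s2^{(m+1)h_s}\le2^{5mh_s}$, that is, by at most $e(h_{s+1}/2)$.

At the remaining steps we use (b).
A step $(\gamma_s,i)$ with $h_s\le i<a_{k+1}$ adds at most $1/e(h_s-2)$.
The only early steps after it lie on $\gamma_1,\dots,\gamma_{s-1}$, so this error is later multiplied by at most $e(h_s/2)$.
For $k'>k$, at most $k'a_{k'+1}$ steps with $i\in I_{k'}$ change the measure, and each adds at most $1/e(a_{k'}-2)$.
Since $h_{m+1}=c_mh\le a_{k+1}$, we get
\[
\rho_*^r(A)\le e(c_mh)\rho^r(A)+\sum_{s=1}^m\frac{a_{k+1}\,e(h_s/2)}{e(h_s-2)}+e(a_{k+1}/2)\sum_{k'>k}\frac{k'a_{k'+1}}{e(a_{k'}-2)}.
\]
Here $h_s\ge10h$ and $100h\le a_{k+1}\le kh$, so the two error terms total at most $1/e(h)$.
\end{proof}

\section{Short descriptions}

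We keep the notation of Section~\ref{sec:sampling}.
For $i\in I_k$ with $k\ge k_*$, put $\hat\imath=\max\{i,g_k\}$.
Given $m\prec u$, call $i\in I_k$ \emph{$m$-low} if $m(k)\ge1$ and $5c_{m(k)}\hat\imath\le a_{k+1}$.
The point of the next lemma is that the measures do not depend on $m$.

\begin{lem}\label{lem:canonical}
Let $K\subset\bS^D$ be closed and $u$-big.
Let $\varphi_i:\bS^D\to O_i$ be continuous, where $|O_i|\le2^{e(4i)}$ for $i\ge a_{k_*}$.
There are probability measures $\kappa_i$ on $O_i$ with the following property.
Let $m\prec u$, and let $W$ be an $m$-enforceable clopen set.
For finitely many $m$-low $i$, let $X_i\subset O_i$ satisfy
\begin{equation}\label{eq:null}
\kappa_i(X_i)<1/e(6c_{m(k)}\hat\imath),\qquad\text{where }i\in I_k.
\end{equation}
Then some $y\in K\cap W$ has $\varphi_i(y)\notin X_i$ for all these $i$.
\end{lem}
\begin{proof}
Suppose that every sequence $\langle\kappa_i\rangle$ has a counterexample $z=(m_z,W_z,\langle X_{z,i}\rangle)$.
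Condition \eqref{eq:null} is open in the compact space of such sequences, so a finite set $Z$ of counterexamples suffices.
Thus for each $\langle\kappa_i\rangle$ there is $z\in Z$ with
\[
\sum_i2^{-i}e(6c_{m_z(k)}\hat\imath)\,\kappa_i(X_{z,i})\le1.
\]
By the minimax theorem, there is a probability measure $\rho$ on $Z$ for which the average of this sum is at most $1$, whatever the $\kappa_i$ are.
For $i\in I_k$, $o\in O_i$ and $1\le l\le k$ with $5c_l\hat\imath\le a_{k+1}$, put
\[
A_{i,o,l}=\{z\in Z:m_z(k)=l\text{ and }o\in X_{z,i}\}.
\]
Taking $\kappa_i$ to be a point mass gives $\rho(A_{i,o,l})\le2^i/e(6c_l\hat\imath)$.

By compactness there is a clopen $C\supseteq K$ such that $C\cap W_z\subset\bigcup_i\varphi_i^{-1}[X_{z,i}]$ for all $z\in Z$.
Apply Lemma~\ref{lem:sampling} with $r=1$, putting $A_{i,o,l}$ into $\cA_h$ for $h=5\hat\imath$.
This family has at most $\hat\imath k2^{e(4\hat\imath)}\le2^{e(h)}$ members.
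We obtain $y$ and $\rho_*$ with
\[
\rho_*(A_{i,o,l})\le\frac{2^ie(5c_l\hat\imath)}{e(6c_l\hat\imath)}+\frac1{e(5\hat\imath)}\le4^{-i}.
\]
But the sets $A_{i,\varphi_i(y),l}$ cover the support of $\rho_*$, and $\sum_ii4^{-i}<1$.
\end{proof}

Let $N$ be a random subset of a finite set $\Lambda$, with distribution $\kappa$ and with $|N|\le M$ always.
Fix $\delta>0$.
For a finite sequence $\sigma$ from $\Lambda$, put
\[
P(\sigma)=\bigl\{\lambda:\kappa(N\supseteq\operatorname{ran}\sigma\cup\{\lambda\})>\delta\,\kappa(N\supseteq\operatorname{ran}\sigma)\bigr\}.
\]
Summing over $\lambda$ shows that $|P(\sigma)|\le M/\delta$.

\begin{lem}\label{lem:kernel}
For every probability measure $\nu$ on $\Lambda$ and every $R\ge1$,
\[
\kappa\bigl\{N:\nu(N\setminus P(\sigma))>2\delta\text{ for all }\sigma\in\Lambda^{<R}\bigr\}\le2^{-R}.
\]
\end{lem}
\begin{proof}
Choose $\lambda_1,\dots,\lambda_R$ according to $\nu$, independently of each other and of $N$.
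Consider the event that $\lambda_j\in N\setminus P(\lambda_1,\dots,\lambda_{j-1})$ for all $j$.
Given $\lambda_1,\dots,\lambda_R$, it has probability at most $\delta^R$.
Given an $N$ in the displayed set, it has probability at least $(2\delta)^R$.
\end{proof}

\section{\texorpdfstring{$\bP$ forces $(*)$}{P forces (*)}}

Together with Theorem~\ref{thm:geometry}, the following proves Theorem~\ref{thm:main}.

\begin{thm}
Assume CH. Then $\bP$ forces $(*)$.
\end{thm}
\begin{proof}
Suppose not.
After passing to an intermediate extension, we may assume that the system is in the ground model and that the trivial condition forces $\dot Y$ to be a counterexample.
Put $\delta_n=2^{-(c-c')n}$.
Increase $r$, setting $\Bad_n(T)=\emptyset$ for the new tuples, so that
\begin{equation}\label{eq:r}
|\Xi_n|(4\delta_n)^r\le2^{-n}\quad\text{for all large }n.
\end{equation}

\medskip\noindent\emph{Step 1: an exceptional parameter.}
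For large $i$ and each $n\in\Omega_i$, fix a map from $e(7i)$ onto the set of lists of at most $9^i$ members of $\Sigma_n^{<r}$.
For $s\in\bS$, let $\cT_n(s)$ consist of the tuples on the lists coded by elements of $s(i)$.
Since $n\ge8^i$, we have $|\cT_n(s)|\le9^ie(2i)=2^{o(n)}$.

Hence for each $\beta$ it is forced that there are $\theta$ and sets $N_n\subset\Lambda_n$ with $|N_n|\le2^{c'n}$ such that $\theta_n\notin\bigcup_{T\in\cT_n(\dot s_\beta)}\Bad_n(T)$ for all large $n$, and
\begin{equation}\label{eq:cover}
\text{every $x\in\dot Y$ satisfies $F_n(\theta_n,x_n)\in N_n$ for infinitely many $n$.}
\end{equation}
Apply Lemma~\ref{lem:copies} to names for these objects, with $O_i$ the set of possible values of $\langle(\theta_n,N_n):n\in\Omega_i\rangle$.
In the resulting extension we obtain $D,u,K$ and continuous functions $\theta_n(y),N_n(y)$, which together form $\varphi_i(y)$.
For all large $n$ and all $y\in K$,
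\begin{equation}\label{eq:avoidtheta}
\theta_n(y)\notin\Bad_n(T)\quad\text{for every }T\in\cT_n(y_{\alpha_0}).
\end{equation}
For large $i$ we have $|O_i|\le2^{e(4i)}$.
Fix $k_*$, $g_k$, $\hat\imath$ and the measures $\kappa_i$ of Lemma~\ref{lem:canonical} for these data.
The property of the measures is absolute to further extensions, since each instance involves only finitely many additional data.

\medskip\noindent\emph{Step 2: a point of $Y$.}
For $n\in\Omega_i$, define $P_n(\sigma)$ as before Lemma~\ref{lem:kernel}, using $\delta_n$ and the distribution of $N_n$ under $\kappa_i$.
Then $|P_n(\sigma)|\le2^{cn}$.

An \emph{$n$-code} is a pair $(\theta,P)$ with $\theta\in\Sigma_n$, $P\subset\Lambda_n$ and $|P|\le2^{cn}$.
Number the $n$-codes, starting with those of the form $(\theta,P_n(\sigma))$ in order of the length of $\sigma$.
For large $i$ all numbers are less than $B_{\hat\imath}$, and for every $R\ge1$,
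\begin{equation}\label{eq:number}
\text{the codes $(\theta,P_n(\sigma))$ with $|\sigma|<R$ have numbers less than $2^{9^iR}$.}
\end{equation}
For $s\in\bS$, let $A_n(s)$ be the union of the sets counted in \eqref{eq:system}, over all sequences of $n$-codes $(\theta_1,P_1),\dots,(\theta_r,P_r)$ whose numbers lie in $s(\hat\imath)$ and for which $(\theta_1,\dots,\theta_r)$ is independent.

Let $T^*$ be the tree whose only restriction is that $|s(g_k)|\le e(2a_k)$ for $k\ge k_*$.
It belongs to $\bQ$, because $g_k/a_{k+1}\to0$.
Its branches satisfy $|s(\hat\imath)|\le e(2i)$, so $|A_n(s)|\le e(2i)^r2^{bn}=2^{bn+o(n)}$.
Since $\dim\dot Y>b$, the condition with $T^*$ at coordinate $\beta$ forces that some $x\in\dot Y$ has $x_n\notin A_n(\dot s_\beta)$ for all large $n$.

Apply Lemma~\ref{lem:copies} again, and work in the resulting extension.
We obtain $D'=\{\alpha'_j:j\in\omega\}$, $u'$, $K'$ and continuous functions $x_n(v)$ such that, for all large $n$ and all $v\in K'$,
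\begin{equation}\label{eq:avoidx}
x_n(v)\notin A_n(v_{\alpha'_0}).
\end{equation}
Put $g'_k=\lceil a_{k+1}/u'(k)\rceil$ for large $k$.

\medskip\noindent\emph{Step 3: reduction to a finite game.}
Choose a large $k_0$ and unbounded rates $m_0,m,m_1,m_2$ that vanish below $k_0$ and satisfy, at each $k\ge k_0$,
\[
m_0\ge7,\qquad m=m_0+1<u,\qquad m_1=8c_m,\qquad m_2=m_1+1,\qquad4c_{m_2}\le u'.
\]
This is possible if $m_0$ grows slowly enough.
We take $k_0$ beyond the thresholds $k_*$ for both $u$ and $u'$, and so large that all estimates stated for large indices hold from $I_{k_0}$ on.
Put $i_0=a_{k_0+1}$ and
\[
M=\bigl\{(y,v)\in K\times K':F_n(\theta_n(y),x_n(v))\notin N_n(y)\text{ for all $i\ge i_0$ and $n\in\Omega_i$}\bigr\}.
\]
Place $D$ before $D'$, and use the schedule $m_0$ on $D$ and $m_1$ on $D'$.
We claim that $M$ is big.

The claim finishes the proof.
Indeed, Lemma~\ref{lem:copies} supplies a copy of $D$ in the remaining iteration and a copy of $D'$ above it.
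By Lemma~\ref{lem:big}, some condition forces the generic sequence on these copies into $M$.
It then forces that the point read from $D'$ belongs to $\dot Y$, and that the objects read from $D$ satisfy \eqref{eq:cover}.
This contradicts the definition of $M$.

Suppose that $M$ is not big.
By compactness, there are clopen sets $C\supseteq K$ and $C'\supseteq K'$ and an integer $L$ such that, with $\Omega^*=\bigcup_{i_0\le i<L}\Omega_i$, the clopen set
\[
M^*=\bigl\{(y,v)\in C\times C':F_n(\theta_n(y),x_n(v))\notin N_n(y)\text{ for all }n\in\Omega^*\bigr\}
\]
is not big.
Shrink $C'$ so that \eqref{eq:avoidx} holds on it for all $n\in\Omega^*$.
The clopen set
\[
W=\{y:\text{the section $M^*_y$ is not $m_1$-big}\}
\]
is then $m_0$-enforceable.

\medskip\noindent\emph{Step 4: many parameters.}
For $n\in\Omega_i$ and $i\in I_k$, put $\eta_n=1/e(a_k-1)$.
We choose $y_0,y_1,\ldots\in K\cap W$, together with $n$-codes $(\theta_{j,n},P_{j,n})$ for $n\in\Omega^*$, where $\theta_{j,n}=\theta_n(y_j)$.
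Write
\[
E_{j,n}=\{x\in\Xi_n:F_n(\theta_{j,n},x)\in N_n(y_j)\setminus P_{j,n}\}.
\]
Let $\nu_{j,n}$ be the probability measure on $\Xi_n$ proportional to the weight $2^{|\{j'<j:x\in E_{j',n}\}|}$.
We arrange the following for every $n\in\Omega^*$, where $n\in\Omega_i$ and $i\in I_k$.
\begin{enumerate}
\item[(i)] For each $l<r$, we have $\theta_{j,n}\in\Bad_n(\theta_{j_1,n},\dots,\theta_{j_l,n})$ for at most an $\eta_n$-fraction of the tuples $j_1<\dots<j_l<j$.
\item[(ii)] $\nu_{j,n}(E_{j,n})\le2\delta_n$.
\item[(iii)] If $i$ is $m$-low, then the number of $(\theta_{j,n},P_{j,n})$ is less than $e(m_1(k)\hat\imath)$.
\end{enumerate}

Suppose that the choices before $j$ have been made.
For each $n$ and $l$ for which tuples as in (i) exist, draw $\lceil(1+\ln|\Sigma_n|)/\eta_n\rceil$ of them at random.
With positive probability, their sets $\Bad_n$ cover every element of $\Sigma_n$ that would violate (i) for this $l$.
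For a fixed $i$, all the tuples needed fit on $O(1/\eta_n)\le e(a_k)$ lists of length at most $9^i$.
The codes of these lists form a demand in $\cD_{m_0(k)}(i)$.
Player I can add it to the demand made at step $(\alpha_0,i)$.
So the set $W'$ of those $y\in W$ for which $y_{\alpha_0}(i)$ contains these codes, for $i_0\le i<L$, is $m$-enforceable.
By \eqref{eq:avoidtheta}, every point of $K\cap W'$ satisfies (i).

For $m$-low $i\in[i_0,L)$, put $R=2^{7c_{m(k)}\hat\imath}$.
Let $X_i$ consist of those $\langle(\theta_n,N_n):n\in\Omega_i\rangle\in O_i$ such that, for some $n$,
\[
\nu_{j,n}\{x:F_n(\theta_n,x)\in N_n\setminus P_n(\sigma)\}>2\delta_n\quad\text{for all }\sigma\in\Lambda_n^{<R}.
\]
Apply Lemma~\ref{lem:kernel} to the image of $\nu_{j,n}$ under $F_n(\theta,\cdot)$, for each $\theta\in\Sigma_n$.
This gives
\[
\kappa_i(X_i)\le2^{-R}\sum_{n\in\Omega_i}|\Sigma_n|<1/e(6c_{m(k)}\hat\imath).
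\]
By Lemma~\ref{lem:canonical}, there is $y_j\in K\cap W'$ with $\varphi_i(y_j)\notin X_i$ for all these $i$.
For $m$-low $i$ we can therefore choose $P_{j,n}=P_n(\sigma)$ with $|\sigma|<R$ satisfying (ii), and (iii) follows from \eqref{eq:number}.
For the other $i$, take $P_{j,n}=N_n(y_j)$.
This completes the construction.

Stop after $J$ points, with $J$ large, and let $\rho$ be uniform on $J$.
By (ii), each step multiplies the total weight on $\Xi_n$ by at most $1+2\delta_n$.
So each $x\in\Xi_n$ belongs to at most $\log|\Xi_n|+3\delta_nJ\le4\delta_nJ$ of the sets $E_{j,n}$.

Let $H_n\subset J^r$ consist of the tuples for which at least one of the following holds: an index is repeated; the parameters $\theta_{j,n}$, listed in increasing order of $j$, are not independent; or the sets $E_{j,n}$ have a common point.
By (i) and \eqref{eq:r},
\begin{equation}\label{eq:H}
\rho^r(H_n)\le r^2/J+r\eta_n+|\Xi_n|(4\delta_n)^r\le(r+2)\eta_n.
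\end{equation}

\medskip\noindent\emph{Step 5: the contradiction.}
For $j<J$, let $W_j$ consist of those $v\notin M^*_{y_j}$ such that $v_{\alpha'_0}(\hat\imath)$ contains the number of $(\theta_{j,n},P_{j,n})$ whenever $n\in\Omega_i\cap\Omega^*$.

At a given level $\hat\imath\in I_k$, this asks for $O(a_{k+1})\le e(a_k)$ numbers.
They form a demand in $\cD_{m_1(k)}(\hat\imath)$.
This is clear if $\hat\imath\ge a_{k+1}/m_1(k)$.
Otherwise the corresponding $i$ are $m$-low, and (iii) applies.
Since $y_j\in W$, the complement of $M^*_{y_j}$ is $m_1$-enforceable.
Hence $W_j$ is $m_2$-enforceable.

Apply Lemma~\ref{lem:sampling} on $D'$ to $u'$, $C'$, $\rho$ and the sets $W_j$.
For $k\ge k_0$, let $\cA_{g'_k}$ consist of the sets $H_n$ with $n\in\Omega_i\cap\Omega^*$ and $i\in I_{k+1}$.
There are $O(a_{k+2})\le2^{e(g'_k)}$ of them, and $c_{m_2(k)}g'_k\le a_{k+1}/2$.
By \eqref{eq:H}, we obtain $v\in C'$ and $\rho_*$ such that, for these $n$,
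\begin{equation}\label{eq:last}
\rho_*^r(H_n)\le\frac{(r+2)\,e(a_{k+1}/2)}{e(a_{k+1}-1)}+\frac1{e(g'_k)}\le\frac2{e(a_{k+1}/k)}.
\end{equation}

Let $S$ be the support of $\rho_*$, and put
\[
U_n=\{j\in S:F_n(\theta_{j,n},x_n(v))\in P_{j,n}\},\qquad U'_n=\{j\in S:x_n(v)\in E_{j,n}\}.
\]
For $j\in S$ we have $(y_j,v)\in(C\times C')\setminus M^*$.
So the sets $U_n$ and $U'_n$, for $n\in\Omega^*$, cover $S$.
By definition, $(U'_n)^r\subset H_n$.
Also $U_n^r\subset H_n$: the numbers of the relevant codes lie in $v_{\alpha'_0}(\hat\imath)$, so an independent tuple would give $x_n(v)\in A_n(v_{\alpha'_0})$, contrary to \eqref{eq:avoidx}.
Now \eqref{eq:last} yields
\[
1\le\sum_{n\in\Omega^*}2\rho_*^r(H_n)^{1/r}\le\sum_{k\ge k_0}O\bigl(2^{a_{k+1}^2}\bigr)\,e(a_{k+1}/k)^{-1/r}.
\]
The implied constant depends only on the system, so the right side is less than $1$ for large $k_0$.
This contradiction proves the claim.
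\end{proof}

\section{\texorpdfstring{$\cov(\mathcal M)<\non(\HDZ)$ is necessary}{cov(M) < non(HDZ) is necessary}}\label{sec:fail}

Sets of size less than $\cov(\mathcal M)$ have strong measure zero, so $\cov(\mathcal M)\le\non(\HDZ)$.
The following variant of Davies's construction shows that \eqref{eq:main} fails when equality holds, and in particular under CH.

\begin{prop}
If $\cov(\mathcal M)=\non(\HDZ)$, then some planar set of dimension at least $1$ has projections of dimension $0$ in a set of directions of dimension $1$.
\end{prop}
\begin{proof}
Let $\mu=\non(\HDZ)$.
By~\cite[Theorem~2.1]{Goto}, $\mu$ is the uniformity of the $s$-dimensional null ideal for every $0<s<1$.
So there is a set $\{z_\alpha:\alpha<\mu\}\subset\R$ of dimension $1$.
The Liouville numbers form a comeager set of dimension $0$.
Since $\mu=\cov(\mathcal M)$, we can choose $w_\alpha$ so that $w_\alpha+z_\beta z_\alpha$ is a Liouville number for all $\beta\le\alpha$.

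The set $E=\{(w_\alpha,z_\alpha):\alpha<\mu\}$ has dimension at least $1$.
Its image under $(w,z)\mapsto w+z_\beta z$ consists of Liouville numbers and fewer than $\mu$ other points.
Hence its projection in the direction $(1,z_\beta)$ has dimension $0$, for every $\beta<\mu$.
\end{proof}

\end{document}
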